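\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\dd}{\,\mathrm d}

\title{Fitting Gaussian mixtures by maximum likelihood in polynomial time
at arbitrary multivariate distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the maximum likelihood fit of a mixture of $k$ Gaussians, with
covariance eigenvalues in $[1,\beta]$, to an arbitrary distribution on $\R^d$
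with a finite second moment. For fixed $k$, $\beta$ and $\eps$, we compute in
polynomial time a density whose expected log-likelihood is at least that of the
best such mixture minus $\eps$. A second algorithm returns a Gaussian mixture
with more components and loses $O(k\log^2(2k\beta))$, whatever the dimension.
Its running time is a function of $k$ and $\beta$ times a fixed polynomial. The
proofs use trimming functions and the comparison of determinants with traces,
two tools from the theory of the minimum covariance determinant.
\end{abstract}

\section{Introduction}

Let $g_\theta$ be the Gaussian density on $\R^d$ with parameter $\theta=(m,Q)$,
where $m$ is the mean and $Q$ the covariance matrix. To fit a mixture of $k$
Gaussians to a distribution $P$ by maximum likelihood is to minimize
\begin{equation}\label{eq:L}
L_P(q)=-\int\log q\dd P\qquad\text{over}\qquad q=\sum_{j=1}^k w_jg_{\theta_j}.
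\end{equation}
At an empirical measure this criterion is unbounded below, and the usual remedy
is to restrict the covariance eigenvalues \cite{hathaway,tclust}. We confine
them to $[1,\beta]$, where the left endpoint fixes the units, and write
$\M(k,\beta)$ for the resulting class. Weights and means are unrestricted.
Problem \eqref{eq:L} is the target of the EM algorithm \cite{em}, and it
underlies model-based clustering, discriminant analysis and density estimation
\cite{fraley}. In these applications $P$ is seldom a Gaussian mixture. The
quality of a fitted density $q$ is then measured by its regret
\[
\reg_P(q)=L_P(q)-\inf_{q^*\in\M(k,\beta)}L_P(q^*),
\]
which is the excess Kullback--Leibler divergence from $P$ when that divergence
is finite.

The algorithmic theory is well developed when $P$ belongs to the model. For
fixed $k$, a Gaussian mixture can be learned in time polynomial in $d$
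\cite{mv,bs,cks}, also when a small fraction of the data is corrupted
\cite{bakshi,lm}. These results need a mixture close to $P$ in total variation,
and they do not bound the regret at a general $P$. For arbitrary data much less
is known. The exact problem is NP-hard already for spherical components
\cite{tosh}. Arora and Kannan \cite{ak} took up the approximation problem and
treated spherical components with a common variance by constant-factor
clustering. Lucic \emph{et al.}\ \cite{lucic} constructed coresets for
components with bounded eigenvalues. Both guarantees are multiplicative in a
cost of order $d$, so at a fixed accuracy they allow a regret of order $d$.
Moreover, a coreset leaves the non-convex optimization in place. The greedy
method of Li and Barron \cite{libarron} likewise requires a non-convex search
over one Gaussian at every step. To our knowledge it has remained open, even for
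two non-spherical components, whether a polynomial-time algorithm can keep the
regret bounded as $d$ grows.

We show that the regret can be made arbitrarily small. For fixed $k$, $\beta$
and $\eps$, and every $P$ with a finite second moment, we compute from a sample,
in polynomial time, a density with $\reg_P(q)\le\eps$. This density is a mixture
of Gaussians and of Gaussians multiplied by non-negative polynomials. The
exponent of the running time is very large, so the result is one of principle.
We also give an algorithm that returns an ordinary Gaussian mixture with
\[
\reg_P(q)=O\bigl(k\log^2(2k\beta)\bigr),
\]
in time $\exp(O(k^2\log^3(2k\beta)))$ times a fixed polynomial. Both outputs lie
outside $\M(k,\beta)$, and for bounded regret some such enlargement is
unavoidable. Gao \emph{et al.}\ \cite{gao1,gao2} study a related problem, that
of finding sets of small volume and given probability under an arbitrary
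distribution. They also gain by enlarging the output class, but the logarithm of
their approximation factor grows as a power of $d$.

Our starting point is the treatment of the minimum covariance determinant by
Cator and Lopuha\"a \cite{cl}. They replace subsets by trimming functions with
values in $[0,1]$. They then compare a determinant with a trace to show that an
exchange of mass is profitable unless the trimming function is cut out by an
ellipsoid. We turn this exchange argument into an algorithm. If any part of a
trimmed distribution is fitted much better by another Gaussian, then a
semidefinite program finds a comparably profitable exchange, along the level
sets of a quadratic form. Several other ingredients have precedents. Splitting
and merging components is a known heuristic \cite{ueda}, and splitting along
quadratic polynomials occurs in list-decodable covariance estimation
\cite{dklpp}. Refining a partition until a potential stalls is the method of
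weak regularity lemmas \cite{fk}. Our rounding is the truncation argument for
Grothendieck-type inequalities \cite{an,nrv}. Further sources are named where
they are used.

Section~\ref{sec:def} contains the definitions. In Section~\ref{sec:split} we
show how to split a trimming function, and what follows when splitting gains
little. Section~\ref{sec:mix} constructs the Gaussian mixture with
dimension-free regret. In Section~\ref{sec:eps} we reduce the regret to $\eps$
and pass from a sample to the distribution. The proofs and the technical lemmas
are collected in the Appendix.

\section{Definitions}\label{sec:def}

We write $\|A\|$ and $\|A\|_F$ for the operator and Frobenius norms, and
$\langle A,B\rangle=\Tr(AB)$ for symmetric matrices. For a closed interval
$\mathcal I$, the matrix $[A]_{\mathcal I}$ arises from a symmetric $A$ by
moving each eigenvalue to the nearest point of $\mathcal I$. Constants in
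$O(\cdot)$, and those denoted by $c,c_1,c_2$, are absolute. Let
$\Theta=\{(m,Q):I\preceq Q\preceq\beta I\}$ and
\[
\ell_\theta(x)=-2\log g_\theta(x)=(x-m)'Q^{-1}(x-m)+\log\det Q+d\log2\pi .
\]
For a list $\bth=(\theta_1,\dots,\theta_k)\in\Theta^k$ put
$F_P(\bth)=\int\min_j\ell_{\theta_j}\dd P$. A mixture is at most its largest
component density, so
\begin{equation}\label{eq:FL}
F_P(\bth^*)\le 2L_P(q^*)\qquad\text{if $q^*$ has components $\bth^*$.}
\end{equation}

Until Section~\ref{sec:sample}, $P$ is supported on $n$ points and
$R_P^2=\int\|x\|^2\dd P$. Polynomial time means polynomial in $d$, $n$,
$\log(2+R_P)$ and the logarithm of the inverse failure probability, which can be
prescribed. We count arithmetic operations on real numbers, and allow
exponentials, logarithms, spectral decompositions and Gaussian draws. Convex
programs are solved to a stated additive accuracy by the ellipsoid method.

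A \emph{trimming function} is a function $\phi:\R^d\to[0,1]$. As in \cite{cl},
$T(\phi)$ and $C(\phi)$ denote the mean and covariance matrix of the probability
measure $\phi P/\int\phi\dd P$.

\begin{lemma}\label{lem:fit}
Let $\mathcal I\subset(0,\infty)$ be a closed interval. Among all $\theta=(m,Q)$
such that the spectrum of $Q$ lies in $\mathcal I$, the integral
$\int\phi\,\ell_\theta\dd P$ is minimized by
$(T(\phi),[C(\phi)]_{\mathcal I})$. The minimum per unit mass is
$d\log2\pi+\sum_i\min_{s\in\mathcal I}(\lambda_i/s+\log s)$, where the
$\lambda_i$ are the eigenvalues of $C(\phi)$.
\end{lemma}

A \emph{partition} is a finite family of trimming functions $\phi_b$ that add up
to one. Functions of mass zero are dropped. Given parameters $\theta_b$, define
\[
p_b=\int\phi_b\dd P,\qquad \Phi=\sum_b\int\phi_b\,\ell_{\theta_b}\dd P .
\]
For the unconstrained fits, $\Phi$ is the determinant criterion
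$\sum_bp_b\log\det C(\phi_b)$ of cluster analysis \cite{scott}, up to a
constant. The mixture $q=\sum_bp_bg_{\theta_b}$ dominates each of its terms, so
\begin{equation}\label{eq:entropy}
2L_P(q)\le\Phi+2\sum_bp_b\log(1/p_b).
\end{equation}
We therefore look for partitions with small $\Phi$ and small entropy.

\subsection{Why the output leaves the model}

Unless $\mathrm{NP}\subset\mathrm{BPP}$, no polynomial-time algorithm with
output in $\M(2,1)$ has bounded regret. To see this, take $n$ integer points,
multiply them by $t$, and let $P$ be their empirical measure. If the means of
$q\in\M(2,1)$ induce a partition with average within-group sum of squares $W$ in
the original units, then $2L_P(q)\ge t^2W+d\log2\pi$. For the optimal partition,
some $q$ attains this bound up to $2\log2$. Distinct values of $W$ differ by at
least $n^{-5}$. Thus bounded regret at $t=n^3$ solves the 2-means problem, which
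is NP-hard \cite{aloise}.

Outside the model the regret can be negative, and our arguments rely on this.
Whenever the data obstruct a step of the algorithm, the obstruction yields a
density that is at least as good as the competing mixture.

\section{Splitting and stability of trimming functions}\label{sec:split}

A \emph{cell} is a trimming function $\phi$ with a parameter $\theta=(m,Q)$ such
that $m=T(\phi)$, $Q\succeq C(\phi)$ and $Q$ is positive definite. Write
\[
\nu=\phi P\Big/\int\phi\dd P,\qquad y=Q^{-1/2}(x-m),\qquad Z=yy'-I .
\]
Let $H$ be symmetric with $\|H\|\le1/2$, and let $\theta_H$ have mean $m$ and
inverse covariance $Q^{-1/2}(I-H)Q^{-1/2}$. Since $\log(1-t)\ge-t-t^2$ for
$|t|\le1/2$,
\begin{equation}\label{eq:trace}
\ell_\theta-\ell_{\theta_H}=y'Hy+\log\det(I-H)\ge\langle H,Z\rangle-\|H\|_F^2 .
\end{equation}
This is the comparison of determinant and trace that we need. It suggests
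measuring the room for improvement in a cell by
\begin{equation}\label{eq:Gamma}
\Gamma=\max\Bigl\{\int f\langle H,Z\rangle\dd\nu-\|H\|_F^2\int f^2\dd\nu\;:\;
|f|\le1,\ H=H',\ \|H\|\le\tfrac12\Bigr\}.
\end{equation}
Our first result says that a fixed fraction of $\Gamma$ can be realized at a
bounded cost in entropy.

\begin{proposition}\label{prop:split}
Given a cell, one can find in randomized polynomial time at most $c\log2d$
trimming functions $\chi_s$ that add up to one, and parameters
$\theta_s=(m,Q_s)$ with $Q_s\succeq Q/2$, such that the masses
$\int\chi_s\dd\nu$ have entropy at most $c$ and
\[
\sum_s\int\chi_s(\ell_\theta-\ell_{\theta_s})\dd\nu\ge\max\{0,\,2^{-11}\Gamma-3\}.
\]
\end{proposition}

The second result is a converse. It involves the Stein divergence \cite{sra}
\[
S(Q,Q_1)=\log\det\frac{Q+Q_1}2-\frac12\log\det Q-\frac12\log\det Q_1\ \ge0,
\]
which is unchanged when both matrices are inverted or subjected to the same
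congruence.

\begin{proposition}\label{prop:stable}
Consider a cell and a trimming function $u$ with $\alpha=\int u\dd\nu$. Let
$M\ge2$, and let $\theta_1=(m_1,Q_1)$ with $Q_1\succeq I/2$. Then
\[
\frac12\int u(\ell_\theta-\ell_{\theta_1})\dd\nu+\alpha S(Q,Q_1)
\le16(1+\log M)(\Gamma+1)+\frac\alpha M\sum_{\lambda_i(Q)\ge M/2}\lambda_i(Q).
\]
\end{proposition}

The dimension does not appear in this bound, and $\alpha$ may be arbitrarily
small. The latter is essential, because a component that accounts for a fraction
$1/d$ of the data can still contribute a constant to the likelihood. The term
$\alpha S(Q,Q_1)$ shows that a cell with small $\Gamma$ and no very large
eigenvalues either beats a competing Gaussian or has nearly the same covariance.

\section{A Gaussian mixture with dimension-free regret}\label{sec:mix}

With constants $c_1,c_2$ that are fixed in the proof, set
\[
M=(c_2k\beta)^{10},\qquad K=c_1k\log M,\qquad\tau=\lceil2K\log M\rceil+1 .
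\]
First project the data on the span of $k$ leading eigenvectors of
$\int xx'\dd P$. Compute centers $\xi_1,\dots,\xi_k$ whose $k$-means cost for
the projected data is within a factor $O(k)$ of the optimum. The best of several
runs of $k$-means++ will do, since its expected cost is at most $8(\log k+2)$
times the optimum \cite{av}. Weights are treated as multiplicities. Now start
from the list in which every entry is $(0,I)$, and perform
$\lceil\log_2(R_P^2+M)\rceil+1$ rounds of the following two steps.

\medskip\noindent\emph{Split.} The partition at level $0$ assigns each point to
an entry $\theta_j$ of the current list with the smallest $\ell_{\theta_j}$. At
level $t$, each $\phi$ becomes a cell with parameter
$(T(\phi),[C(\phi)]_{[2^{-t},\infty)})$. For $t<\tau$,
Proposition~\ref{prop:split} replaces it by the functions $\phi\chi_s$ at level
$t+1$. Record the mixture $\sum_bp_bg_{\theta_b}$ of every level.

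\medskip\noindent\emph{Merge.} Consider all lists of $k$ parameters of the form
$(\xi_i,[Q_b]_{[1,\beta]})$, where $Q_b$ is the covariance parameter of a cell
at level $\tau-1$. One that minimizes $F_P$ becomes the current list.

\medskip
Let $\widehat q$ be the recorded mixture with the smallest $L_P$, and let
$\widehat\bth$ be the list that entered the last round.

\begin{theorem}\label{th:mix}
The algorithm runs in time $\exp(O(k^2\log^3(2k\beta)))$ times a fixed
polynomial. The mixture $\widehat q$ has at most $k(c\log2d)^\tau$ components,
whose covariance matrices are at least $2^{-\tau}I$. Outside an event of the
prescribed failure probability, the following hold for every
$\bth^*\in\Theta^k$:
\begin{enumerate}
\item[(i)] $2L_P(\widehat q)\le F_P(\bth^*)+\omega$, where $\omega\ge1$ is a
constant multiple of $k\log^2(2k\beta)$;
\item[(ii)] either $2L_P(\widehat q)\le F_P(\bth^*)$, or
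$F_P(\widehat\bth)\le F_P(\bth^*)+M$.
\end{enumerate}
\end{theorem}

By \eqref{eq:FL}, part (i) bounds the regret of $\widehat q$. Part (ii) is a
dichotomy. Either the larger mixture is at least as good as the competitor, or
we have found $k$ Gaussians inside the model that come within a dimension-free
distance of its criterion value. Splitting alone would need a depth, and hence
an entropy, that grows with $d$. Merging resets the entropy, while each round
halves the excess of the criterion.

\section{Arbitrarily small regret}\label{sec:eps}

Let $P$ be uniform on $n$ points and let $0<\eps<1/2$. Set
\[
\delta=\frac{\eps}{2\omega+2\log(1/\eps)},\qquad
r=\Bigl\lceil\frac{M+\log2k}{\delta}\Bigr\rceil,\qquad B=e(2r)^4 .
\]
The degree $D=\exp((2k\beta/\eps)^{O(1)})$ is fixed in the proof. The algorithm
has three steps.

\medskip\noindent\emph{Step 1.} Run the algorithm of Section~\ref{sec:mix}. Call
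the resulting mixture $q_1$, and let $g_1,\dots,g_k$ be the densities in
$\widehat\bth$. Divide $\R^d$ into sets $W_b$ on which $g_b$ is the largest of
these.

\medskip\noindent\emph{Step 2.} Maximize $\int\phi\dd P$, to accuracy $\delta$,
over the trimming functions that satisfy
\begin{equation}\label{eq:filter}
\int_{W_b}\phi f^2\dd P\le B\int f^2g_b\dd x
\qquad\text{for all $b$ and all polynomials $f$ of degree at most $4$.}
\end{equation}
If the value found is at least $1-2\delta$, scale $\phi$ down to mass
$1-2\delta$, and let $q_2$ be the mixture of Section~\ref{sec:mix} for the
trimmed-off distribution $(1-\phi)P/(2\delta)$. Otherwise put $q_2=q_1$.

\medskip\noindent\emph{Step 3.} Minimize $L_P$, to accuracy $\eps$, over the
probability densities
\begin{equation}\label{eq:class}
\lambda_1q_1+\lambda_2q_2+\sum_{b=1}^k\pi_bg_b,
\qquad\lambda_1\ge\eps,\quad\lambda_2\ge0,
\end{equation}
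where each $\pi_b$ is a sum of squares of polynomials and has degree at most
$D$.

\medskip
Step 2 is a semidefinite program. Conditions like \eqref{eq:filter} are used for
outlier removal in \cite{dks,gssv}. Step 3 is a convex program in the weights
and in the Gram matrices of the $\pi_b$, whose traces in the orthonormal Hermite
bases are the masses $\int\pi_bg_b\dd x$. Densities of this kind go back at
least to Gallant and Nychka \cite{gn}.

\begin{theorem}\label{th:eps}
The algorithm runs in time $(2d)^{O(D)}$ times a fixed polynomial. Outside an
event of the prescribed failure probability, its output satisfies
$\reg_P(q)=O(\eps)$.
\end{theorem}

The data kept in Step 2 have moments dominated by Gaussian moments, and there
polynomials can imitate the competing mixture. The data trimmed off are so few
that Theorem~\ref{th:mix} suffices for them. If too much has to be trimmed, the
dual of Step 2 supplies a polynomial that beats the competitor.

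\subsection{Learning from a sample}\label{sec:sample}

On a finite set, a density with enough parameters can simply memorize the data.
The number of parameters in our outputs does not depend on $n$, so the
guarantees carry over to the underlying distribution. This gives the main
result.

\begin{theorem}\label{th:main}
Let $P$ be any distribution on $\R^d$ with $\int\|x\|^2\dd P\le R^2$, where
$R\ge1$ is known. From independent observations one can compute, with
probability at least $0.9$,
\begin{enumerate}
\item[(i)] a probability density with $\reg_P(q)\le\eps$, with time and sample
size polynomial in $(2d)^D$ and $\log2R$, where
$D=\exp((2k\beta/\eps)^{O(1)})$;
\item[(ii)] a Gaussian mixture with $\reg_P(q)=O(k\log^2(2k\beta))$, with time
and sample size $\exp(O(k^2\log^3(2k\beta)))$ times a fixed polynomial in $d$
and $\log2R$.
\end{enumerate}
\end{theorem}

Because $\beta$ enters part (ii) only through its logarithm, the upper bound on
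the eigenvalues can be dropped for bounded data.

\begin{corollary}\label{cor:main}
Suppose that $P$ is supported on the ball of radius $R\ge1$ around the origin.
Then part (ii), with $\beta=R^2$, holds against all mixtures of $k$ Gaussians
with covariance matrices at least $I$.
\end{corollary}

For fixed $k$ and $R$ polynomial in $d$, this gives regret $O(\log^2d)$ in
quasi-polynomial time. We do not know whether regret $\eps$ can be reached in
polynomial time with an ordinary Gaussian mixture, or how far $D$ can be
reduced.

\appendix
\section{Appendix}

\subsection{Proofs of splitting and stability (Sections \ref{sec:def} and
\ref{sec:split})}

\begin{proof}[Proof of Lemma \ref{lem:fit}]
For each $Q$ the best mean is $T(\phi)$. Let $a_i$ be the diagonal entries of
$Q^{-1}$ in an eigenbasis of $C(\phi)$, so that $1/a_i\in\mathcal I$. By
Hadamard's inequality,
\[
\Tr(Q^{-1}C(\phi))+\log\det Q\ge\sum_i(a_i\lambda_i-\log a_i),
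\]
with equality if $Q$ is diagonal. The $i$th term is smallest when $1/a_i$ is the
point of $\mathcal I$ nearest to $\lambda_i$.
\end{proof}

The proof of Proposition~\ref{prop:split} needs one lemma, which we also apply
to $1\times1$ matrices.

\begin{lemma}\label{lem:trunc}
Let $H$ be a centered Gaussian symmetric matrix with $V=\E H^2\preceq I$, and
let $\bar H=[H]_{[-2,2]}$. Then $\E(H-\bar H)^2\preceq V/16$.
\end{lemma}

\begin{proof}
Write $H=\sum_l\zeta_lH_l$ with independent standard normal $\zeta_l$, so that
$V=\sum_lH_l^2$ and
\[
\E H^4=V^2+\sum_{l,m}(H_lH_m)^2+\sum_lH_lVH_l .
\]
Every square matrix satisfies $X^2+(X')^2\preceq XX'+X'X$. Summing this over
$X=H_lH_m$ shows that the second term is at most the third. The first and third
terms are at most $V$, so $\E H^4\preceq3V$. Since $(|t|-2)_+\le t^2/8$, we have
$(H-\bar H)^2\preceq H^4/64$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
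Let $p\in[1/d,1]$ and $\rho\in[1,d]$ be integer powers of $4$. Let $v(p,\rho)$
be the maximum of $\E\int f\langle H,Z\rangle\dd\nu$ over all random functions
$f$ and random symmetric matrices $H$ such that
\[
\E f(x)^2\le1\ \text{ for all }x,\qquad\E\int f^2\dd\nu\le p,\qquad
\E H^2\preceq I,\qquad\E\|H\|_F^2\le\rho .
\]
This is a semidefinite program in the joint second moments, and every feasible
moment matrix is realized by a centered Gaussian pair $(f,H)$.

Take a maximizer $(f_0,H_0)$ of \eqref{eq:Gamma}. Let $p$ and $\rho$ be the
smallest powers of $4$ with $p\ge\max\{\int f_0^2\dd\nu,1/d\}$ and
$\rho\ge\max\{\|H_0\|_F^2,1\}$. As $\|H_0\|_F^2\le d/4$, we have
$p\rho\le16\|H_0\|_F^2\int f_0^2\dd\nu+36$. The pair $(f_0,H_0)$ is feasible, so
\begin{equation}\label{eq:v}
v=v(p,\rho)\ge\Gamma+p\rho/16-3 .
\end{equation}
The algorithm tries all pairs $(p,\rho)$, and we analyse this one.

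Compute a Gaussian pair $(f,H)$ with value at least $v-1$. Put
$\bar f=[f]_{[-2,2]}$ and $\bar H=[H]_{[-2,2]}$. By Lemma~\ref{lem:trunc}, both
$(4(f-\bar f),H)$ and $(\bar f,4(H-\bar H))$ are feasible. Hence
$\E\int\bar f\langle\bar H,Z\rangle\dd\nu\ge v/2-1$. Define
\[
\gamma=2^{-9},\qquad\bar p=\int\bar f^2\dd\nu,\qquad
G=\gamma\int\bar f\langle\bar H,Z\rangle\dd\nu-5\gamma^2\bar p\,\|\bar H\|_F^2 .
\]
Jointly Gaussian centered variables satisfy
$\E\zeta_1^2\zeta_2^2\le3\,\E\zeta_1^2\,\E\zeta_2^2$, so
$\E(\bar p\|\bar H\|_F^2)\le3p\rho$. With \eqref{eq:v} and $15\gamma\le1/32$,
this gives $\E G\ge\gamma\Gamma/2-1$. On the other hand $G\le\Gamma$, because
$(\bar f/2,2\gamma\bar H)$ is admissible in \eqref{eq:Gamma}. By Markov's
inequality for $\Gamma-G$, we have $G\ge\gamma\Gamma/4-2$ with probability at
least $\gamma/4$. We keep the largest $G$ among repeated draws.

Let $i_0$ be the largest integer with $4^{i_0}\le\max\{\bar p,1/d\}$. Consider
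the $O(\log2d)$ values $s=0$ and $s=\pm2^i$, $i_0\le i\le1$. Write $\bar f(x)$
as a convex combination of the two neighboring values, and let $\chi_s(x)$ be
the weight of $s$. Then
\[
\sum_ss\chi_s=\bar f,\qquad\sum_ss^2\chi_s\le4\bar f^2+4^{i_0}.
\]
Since $\bar p<4^{i_0+1}$, the values $\pm2^i$ have total mass at most
$17\cdot4^{i_0-i}$, so the entropy is bounded by an absolute constant. Let
$\theta_s$ be the parameter in \eqref{eq:trace} for the matrix
$\gamma s\bar H$, whose norm is at most $1/2$. Then $Q_s\succeq Q/2$. Using
$\|\bar H\|_F^2\le4d$, we get
\[
\sum_s\int\chi_s(\ell_\theta-\ell_{\theta_s})\dd\nu
\ge\gamma\int\bar f\langle\bar H,Z\rangle\dd\nu
-\gamma^2\|\bar H\|_F^2(5\bar p+1/d)\ge G-1 .
\]
If $G<1$, we leave the cell unsplit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
Assume $\alpha>0$. Let $\bar y$ and $\Sigma$ be the mean and covariance matrix
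of $y$ under $u\nu/\alpha$. Since $\int yy'\dd\nu\preceq I$, the
Cauchy--Schwarz inequality gives $\alpha\|\bar y\|^2\le1$. Put
$A=Q^{1/2}Q_1^{-1}Q^{1/2}$ and $A_1=(I+A)/2$. Then
\[
\frac1\alpha\int u(\ell_\theta-\ell_{\theta_1})\dd\nu
\le\|\bar y\|^2+\Tr((I-A)\Sigma)+\log\det A,
\]
and $S(Q,Q_1)=\log\det A_1-\frac12\log\det A$. Let $a_i$ be the eigenvalues of
$A_1$, and let $s_i\ge0$ be the diagonal entries of $\Sigma$ in its eigenbasis.
The left side of the asserted inequality is then at most
\begin{equation}\label{eq:sum}
\frac12+\alpha\sum_i\bigl(\log a_i-(a_i-1)s_i\bigr).
\end{equation}

Define $\psi(t)=\max_{|h|\le1/2}(ht-h^2)$. It equals $t^2/4$ for $|t|\le1$ and
$|t|/2-1/4$ otherwise. If $s\ge1/2$, then
$\log a-(a-1)s\le s-1-\log s\le4\psi(s-1)$. If $0\le s<1/2$, then
$\log a-(a-1)s\le\log a+1/2$ and $\psi(s-1)\ge1/16$. In both cases
\begin{equation}\label{eq:scalar}
\log a-(a-1)s\le16(1+\log M)\psi(s-1)+\log^+(a/M).
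\end{equation}
There is a matrix $H$, diagonal in the same basis and with $\|H\|\le1/2$, such
that $\sum_i\psi(s_i-1)=\langle H,\Sigma-I\rangle-\|H\|_F^2$. As $u^2\le u$,
\[
\alpha\sum_i\psi(s_i-1)
=\int u\langle H,Z\rangle\dd\nu-\alpha\bar y'H\bar y-\alpha\|H\|_F^2
\le\Gamma+\frac12 .
\]
Finally, $A\preceq2Q$ implies $a_i\le\frac12+\lambda_i(Q)$ for the ordered
eigenvalues. So if $a_i>M$, then $\lambda_i(Q)\ge M/2$ and
$\log(a_i/M)\le\lambda_i(Q)/M$. Insert these bounds and \eqref{eq:scalar} in
\eqref{eq:sum}.
\end{proof}

\subsection{Proof of the dimension-free bound (Section \ref{sec:mix})}

The merging step rests on two lemmas.

\begin{lemma}\label{lem:clip}
Let $Q$ be positive definite and $I\preceq\Sigma\preceq\beta I$. Then
$\|([Q]_{[1,\beta]})^{-1}-\Sigma^{-1}\|_F^2\le48\,S(Q,\Sigma)$.
\end{lemma}

\begin{proof}
Put $A=Q^{-1}$, $A_1=\Sigma^{-1}$ and $S=S(Q,\Sigma)$. For
$Y=(A+A_1)^{-1/2}(A-A_1)(A+A_1)^{-1/2}$ we have
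$S=-\frac12\log\det(I-Y^2)\ge\frac12\|Y\|_F^2$. Work in an eigenbasis of $A$,
with eigenvalues $a_i$. Because $A+A_1\preceq A+I$,
\[
\sum_{i,l}\frac{(A-A_1)_{il}^2}{(1+a_i)(1+a_l)}\le\|Y\|_F^2\le2S .
\]
Let $U=[A]_{[1/\beta,1]}-A_1$, which is the matrix to be bounded. The diagonal
entries of $A_1$ lie in $[1/\beta,1]$, so $|U_{il}|\le|(A-A_1)_{il}|$. The
entries with $a_i,a_l\le3$ therefore contribute at most $32S$ to $\|U\|_F^2$.
Each index with $a_i>3$ contributes at least $1/4$ to the displayed sum, so
there are at most $8S$ such indices. As $\|U\|\le1$, their rows and columns
contribute at most $16S$.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $u_1,\dots,u_k$ be indicator functions that add up to one, with masses
$\alpha_j$ and means $\mu_j=T(u_j)$. Let $\theta_j^*=(\mu_j,\Sigma_j)\in\Theta$
and $F^*=\sum_j\int u_j\ell_{\theta_j^*}\dd P$. Suppose that, for some $V\ge0$,
\begin{enumerate}
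\item[(a)] $\sum_j\int u_j\ell_{\theta_j}\dd P\ge F^*-V$ for all parameters
$\theta_j$ with covariance matrices at least $I/2$;
\item[(b)] $\sum_j\alpha_jS(Q_j,\Sigma_j)\le V$ for certain positive definite
$Q_1,\dots,Q_k$.
\end{enumerate}
Then for suitable indices $i_j$, the list with entries
$(\xi_{i_j},[Q_j]_{[1,\beta]})$ has $F_P\le F^*+O(k^2\beta^3(V+1))$.
\end{lemma}

\begin{proof}
Indices with $\alpha_j=0$ are ignored. Write $C_j=C(u_j)$. Let $\Lambda$ be the
largest eigenvalue of $\sum_j\alpha_jC_j$, with unit eigenvector $v$. Apply (a)
with means $\mu_j$ and inverse covariances $\Sigma_j^{-1}-vv'/(2\beta)$. This
gives $\Lambda/(2\beta)-\log2\le V$, so $\Lambda\le2\beta(V+1)$.

For the means we use a standard argument of spectral clustering \cite{as}. Let
$X$ and $Y$ have rows $P(\{x\})^{1/2}x'$ and $P(\{x\})^{1/2}\mu(x)'$, where
$\mu(x)=\sum_ju_j(x)\mu_j$. Then $Y$ has rank at most $k$ and
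$\|X-Y\|^2=\Lambda$. Let $\Pi$ be the projection used by the algorithm. The
matrix $X\Pi$ is a best approximation of rank $k$ to $X$, so
$\|X\Pi-Y\|\le2\sqrt\Lambda$. This difference has rank at most $2k$, hence
$\int\|\Pi x-\mu(x)\|^2\dd P\le8k\Lambda$. The centers $\xi_i$ therefore have
cost $O(k^2\Lambda)$ for the projected data. If $\xi_{i_j}$ is the center
nearest to $\mu_j$, the triangle inequality yields
\begin{equation}\label{eq:means}
\sum_j\alpha_j\|\xi_{i_j}-\mu_j\|^2=O(k^2\Lambda)=O(k^2\beta(V+1)).
\end{equation}

Next put $A_j=([Q_j]_{[1,\beta]})^{-1}$ and $U_j=A_j-\Sigma_j^{-1}$. Then
$\|U_j\|\le1$, and $\sum_j\alpha_j\|U_j\|_F^2\le48V$ by (b) and
Lemma~\ref{lem:clip}. Apply (a) with means $\mu_j$ and inverse covariances
$\Sigma_j^{-1}-U_j/(2\beta)$. These are positive definite and at most $2I$. The
inequality in \eqref{eq:trace}, with
$H=\Sigma_j^{1/2}U_j\Sigma_j^{1/2}/(2\beta)$, gives
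\begin{equation}\label{eq:linear}
\sum_j\alpha_j\Bigl(\frac{\langle U_j,C_j-\Sigma_j\rangle}{2\beta}
-\frac{\|U_j\|_F^2}4\Bigr)\le V .
\end{equation}
The eigenvalues $a$ of $\Sigma_jA_j$ are at least $1/\beta$, so
$a-1-\log a\le(a-1)^2/a\le\beta(a-1)^2$. Consequently, for
$\theta_j=(\xi_{i_j},A_j^{-1})$,
\[
\frac1{\alpha_j}\int u_j(\ell_{\theta_j}-\ell_{\theta_j^*})\dd P
\le\|\xi_{i_j}-\mu_j\|^2+\langle U_j,C_j-\Sigma_j\rangle+\beta^3\|U_j\|_F^2 .
\]
Multiply by $\alpha_j$, sum over $j$, and use \eqref{eq:means} and
\eqref{eq:linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mix}]
The bounds on the components follow from the construction. Since
$(\log2d)^s\le2d\,s^s$ for integers $s\ge1$, each merging step examines at most
$d\exp(O(k\tau\log k\tau))$ lists. This gives the running time. Assume that the
computation of the centers and all calls to Proposition~\ref{prop:split}
succeed. This event does not depend on $\bth^*$.

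Fix $\bth^*$, and let $u_j$ be the indicator of the set where
$\ell_{\theta_j^*}$ is smallest, with ties broken by index. Replace the mean in
$\theta_j^*$ by $T(u_j)$, and define $F^*$ as in Lemma~\ref{lem:merge}. This
number is at most the original $F_P(\bth^*)$, and at least $d\log2\pi$. If
$2L_P(\widehat q)\le F^*$, both assertions hold, so suppose otherwise.

Consider a round that starts from a list $\bth$, and let $\Phi_t$ be the
criterion at level $t$. By the chain rule, every level has entropy at most
$h=\log k+c\tau$. Define
\[
E=F_P(\bth)-F^*+2h,\qquad\Delta_t=\Phi_t-F^*+2h .
\]
By \eqref{eq:entropy} and our supposition, $\Delta_t>0$ for all $t\le\tau$. Let
$\Gamma_t$ be the average of $\Gamma$ over the cells at level $t$, with weights
$p_b$. Lemma~\ref{lem:fit} and Proposition~\ref{prop:split} show that
$\Delta_0\le E$ and
\begin{equation}\label{eq:gain}
G_t:=\Delta_t-\Delta_{t+1}\ge\max\{0,2^{-11}\Gamma_t-3\}.
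\end{equation}

We first bound the large eigenvalues. Each cell descends from one entry of
$\bth$, which lies in $\Theta$. Compare the minima in Lemma~\ref{lem:fit} for
the intervals $[1,\beta]$ and $[2^{-t},\infty)$. The difference is non-negative
term by term. For an eigenvalue $\lambda\ge8\beta$ it equals
$\lambda/\beta-1-\log(\lambda/\beta)\ge\lambda/(2\beta)$. Hence
\[
\sum_bp_b\sum_{\lambda_i(Q_b)\ge8\beta}\lambda_i(Q_b)
\le2\beta\bigl(F_P(\bth)-\Phi_t\bigr)\le2\beta E .
\]
Now apply Proposition~\ref{prop:stable} to each cell and each $u_j$, and add up.
Take $c_2$ so large that $M\ge16\beta$. By \eqref{eq:gain} there is an absolute
$c_1\ge1$ such that, for all $t<\tau$ and all parameters $\theta_j$ with
covariance matrices $\widetilde Q_j\succeq I/2$,
\begin{equation}\label{eq:key}
\frac12\Bigl(\Phi_t-\sum_j\int u_j\ell_{\theta_j}\dd P\Bigr)
+\sum_{b,j}S(Q_b,\widetilde Q_j)\int\phi_bu_j\dd P
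\le K(G_t+1)+\frac{2\beta E}M .
\end{equation}

With $\theta_j=\theta_j^*$ this gives $\Delta_t\le2KG_t+e_0$, where
$e_0=2K+2h+4\beta E/M$. Therefore
\[
\Delta_{t+1}-e_0\le\Bigl(1-\frac1{2K}\Bigr)(\Delta_t-e_0),
\]
and by the choice of $\tau$,
\begin{equation}\label{eq:Delta}
\Delta_{\tau-1}\le2K+2h+5\beta E/M .
\end{equation}
Since $\Delta_\tau>0$, the same bound holds for $G_{\tau-1}$. Put
\[
V=2h+2K(G_{\tau-1}+1)+4\beta E/M=O\bigl(K(K+h+\beta E/M)\bigr).
\]
As $\Phi_{\tau-1}>F^*-2h$, inequality \eqref{eq:key} at level $\tau-1$ implies
condition (a) of Lemma~\ref{lem:merge}. With $\theta_j=\theta_j^*$ it also
implies (b), if $Q_j$ is taken to be the $Q_b$ that minimizes
$S(Q_b,\Sigma_j)$. So the value of $E$ in the next round satisfies
\[
E_{\mathrm{new}}\le O\bigl(k^2\beta^3K(K+h+\beta E/M)\bigr).
\]
Here $K=O(k\log M)$ and $h=O(k\log^2M)$, with constants that do not depend on
$c_2$. For $c_2$ large enough we obtain $2h\le M$ and
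$E_{\mathrm{new}}\le E/2+M/(4\beta)$.

In the first round $E\le R_P^2+2h\le R_P^2+M$. In the last round, therefore,
$E\le1+M/(2\beta)\le M/\beta$, which proves (ii). In that round
\eqref{eq:entropy} and \eqref{eq:Delta} give
$2L_P(\widehat q)\le F^*+\Delta_{\tau-1}\le F^*+2K+2h+5$, which proves (i).
\end{proof}

\subsection{Proofs of arbitrarily small regret (Section \ref{sec:eps})}

We use Gaussian hypercontractivity \cite[Chapter 5]{janson}. For a polynomial
$f$ of degree at most $l$ and $s\ge2$, the norms with respect to any Gaussian
measure satisfy
\begin{equation}\label{eq:hyper}
\|f\|_s\le(s-1)^{l/2}\|f\|_2 .
\end{equation}
We also need two lemmas. The polynomial in the second is a product of Taylor
polynomials with geometrically growing degrees, a device taken from Bakshi
\emph{et al.}\ \cite{blmt}.

\begin{lemma}\label{lem:KL}
Let $g,g_1,g_2$ be Gaussian densities with parameters in $\Theta$.
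\begin{enumerate}
\item[(i)] Under $g$, the quadratic polynomial $\log(g_1/g)$ has mean $-\kappa$
and variance at most $2\beta\kappa$, where $\kappa=\KL(g\|g_1)$.
\item[(ii)] $\KL(g\|g_1)\le4\beta^4\bigl(\KL(g\|g_2)+\KL(g_1\|g_2)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In coordinates that standardize $g$, let $g_1$ have mean $v$ and inverse
covariance $A$. The eigenvalues $a_i$ of $A$ lie in $[1/\beta,\beta]$. We have
$2\kappa=\sum_i(a_i-1-\log a_i)+v'Av$, and the variance equals
$\frac12\sum_i(a_i-1)^2+\|Av\|^2$. On $[1/\beta,\beta]$,
\[
(a-1)^2/(2\beta)\le a-1-\log a\le\beta(a-1)^2,
\]
which gives (i). In the original coordinates the same inequalities give
$\rho^2/(4\beta^3)\le\kappa\le\beta\rho^2/2$, where
$\rho^2=\|m-m_1\|^2+\|Q-Q_1\|_F^2$. Part (ii) follows from the triangle
inequality for $\rho$.
\end{proof}

\begin{lemma}\label{lem:poly}
Let $\sigma\ge1$, let $N\ge30\sigma$ be an integer, and let $m\ge1$ be odd.
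There is a positive polynomial $\pi$ on $\R$, of degree at most $m3^{N+1}/2$,
such that $\pi(t)\ge(1-2^{-m})e^t$ for $t\le N$, and
\[
\E\pi(X)\le\E e^X+2^{-m}
\]
for every random variable with $\|X\|_s\le\sigma s$ for all $s\ge2$.
\end{lemma}

\begin{proof}
Put $m_i=3^im$ and $\pi(t)=\prod_{i=1}^Np_i(t/N)$, where
$p_i(y)=\sum_{l<m_i}y^l/l!$. As $m_i$ is odd, Taylor's theorem gives
\[
e^y\le p_i(y)\le e^y+\frac{|y|^{m_i}}{m_i!}\quad(y\le0),\qquad
e^y\Bigl(1-\frac{y^{m_i}}{m_i!}\Bigr)\le p_i(y)\le e^y\quad(y\ge0).
\]
Each $p_i$ is positive, and $\sum_i1/m_i!\le2^{-m}$. This proves the lower
bound. Moreover, for all $t$,
\[
\pi(t)\le e^t+\sum_{J\ne\emptyset}\prod_{i\in J}\frac{|t/N|^{m_i}}{m_i!},
\]
where $J$ runs over subsets of $\{1,\dots,N\}$. Fix $J$ and put
$s=\sum_{i\in J}m_i$. At $t=X$ the corresponding term has expectation at most
$(e\sigma/N)^s\prod_{i\in J}(s/m_i)^{m_i}$. The $l$th largest of the
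probabilities $m_i/s$ is at most $3^{1-l}$. By Gibbs' inequality their entropy
is at most $\sum_ll\,3^{1-l}\log2<\log5$, so the last product is at most $5^s$.
The expectation is thus at most $2^{-s}$. The sum over $J$ is at most
$\prod_i(1+2^{-m_i})-1\le2^{-m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:eps}]
The programs in Steps 2 and 3 have size $n(2d)^{O(D)}$, which gives the running
time. Fix $q^*=\sum_jw_jg_j^*\in\M(k,\beta)$. It suffices to find a function $q$
of the form \eqref{eq:class}, without the restriction $\lambda_1\ge\eps$, that
has mass at most $1+3\eps$ and satisfies $\int\log(q^*/q)\dd P\le O(\eps)$.
Normalizing it and mixing it with $q_1$ costs only $O(\eps)$.

If $L_P(q_1)\le L_P(q^*)$, take $q=q_1$. Otherwise Theorem~\ref{th:mix}(ii) and
\eqref{eq:FL} give
\begin{equation}\label{eq:warm}
\int\log(q^*/\bar g)\dd P\le M/2,\qquad\text{where }\bar g=\max_bg_b .
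\end{equation}

\emph{Case 1: no trimming function of mass at least $1-\delta$ satisfies
\eqref{eq:filter}.} Consider the $k$-tuples $(\pi_b)$ of sums of squares of
degree at most $8$ with $\sum_b\int\pi_bg_b\dd x=1$. They form a compact convex
set, as do the trimming functions of mass at least $1-\delta$. By the minimax
theorem there is one tuple such that $\pi=\sum_b1_{W_b}\pi_b$ satisfies
$\int\phi\pi\dd P>B$ for all these $\phi$. The indicator of $\{\pi\le B\}$
violates this inequality, so $P(\pi>B)>\delta$. Applying \eqref{eq:hyper} to
each square gives $\|\pi_b\|_r\le(2r)^4$ under $g_b$. Hence
\[
q=\frac1{2k}\sum_b\Bigl(1+\frac{\pi_b^r}{(2r)^{4r}}\Bigr)g_b
\]
has mass at most one. It is at least $\bar g/(2k)$ everywhere, and at least
$e^r\bar g/(2k)$ on $\{\pi>B\}$. Thus
$\int\log(q/\bar g)\dd P\ge r\delta-\log2k\ge M$. By \eqref{eq:warm}, $q$ is
better than $q^*$. It is of the required form if $D\ge8r$.

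\emph{Case 2: such a trimming function exists.} Then Step 2 returns a $\phi$ of
mass $1-2\delta$ that satisfies \eqref{eq:filter}. Put
\[
z_{bj}=\log(g_j^*/g_b),\qquad\kappa_{bj}=\KL(g_b\|g_j^*),\qquad
t_0=\log(k/\eps),\qquad B_1=324\beta^2B .
\]
By \eqref{eq:filter}, \eqref{eq:hyper} and Lemma~\ref{lem:KL}(i),
\begin{equation}\label{eq:fourth}
\int_{W_b}\phi\,(z_{bj}+\kappa_{bj})^4\dd P\le B_1\kappa_{bj}^2,
\qquad\text{and so}\qquad\int_{W_b}\phi\,(z_{bj}^+)^2\dd P\le B_1 .
\end{equation}
The second bound follows from $4\kappa z\le(z+\kappa)^2$, and is trivial if
$\kappa_{bj}=0$.

Let $\kappa_0\ge\max\{1,2t_0\}$ be a threshold, chosen below. Call $j$
\emph{near} if $\kappa_{bj}\le\kappa_0$ for some $b$. In that case fix one such
index $b(j)$, and write $z_j=z_{b(j)j}$. For any $b$ with
$\kappa_{bj}\le\kappa_0$ we have $z_j=z_{bj}-\log(g_{b(j)}/g_b)$, and
$\KL(g_b\|g_{b(j)})\le8\beta^4\kappa_0$ by Lemma~\ref{lem:KL}(ii). Part (i) of
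that lemma then gives
\begin{equation}\label{eq:sigma}
\|z_j\|_2\le\sigma:=19\beta^4\kappa_0\qquad\text{under }g_b .
\end{equation}
Take $\pi$ from Lemma~\ref{lem:poly}, with $m$ the smallest odd integer such
that $2^{-m}\le\eps$, and with $N\ge30\sigma$ chosen below. Define
\[
q=\sum_{j\text{ near}}w_j\,\pi(z_j)\,g_{b(j)}+\frac\eps k\sum_bg_b+\eps q_2 .
\]
A positive polynomial in one variable is a sum of squares, so $q$ has the
required form if $D\ge m3^{N+1}$. By \eqref{eq:sigma} for $b=b(j)$,
\eqref{eq:hyper} and $\int e^{z_j}g_{b(j)}\dd x=1$, its mass is at most
$1+3\eps$.

Call $x\in W_b$ \emph{bad} if there is a $j$ with $z_{bj}(x)>-t_0$ such that
either $j$ is not near or $z_j(x)>N$. Suppose that $x$ is not bad. The terms of
$q^*(x)$ with $z_{bj}(x)\le-t_0$ add up to at most $\eps g_b(x)/k$. Every other
term, multiplied by $1-\eps$, is at most the corresponding term in the first sum
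of $q(x)$. Hence $q(x)\ge(1-\eps)q^*(x)$. At a bad point of $W_b$ we still have
$\log(q^*/q)\le t_0+\max_jz_{bj}^+$.

We bound the $\phi P$-mass of the bad points, one pair $(b,j)$ at a time. If
$\kappa_{bj}>\kappa_0$, then $z_{bj}>-t_0$ implies
$z_{bj}+\kappa_{bj}>\kappa_{bj}/2$. By \eqref{eq:fourth} this event has mass at
most $16B_1/\kappa_0^2$ in $W_b$. If $\kappa_{bj}\le\kappa_0$, then $j$ is near.
By \eqref{eq:filter}, \eqref{eq:hyper} and \eqref{eq:sigma}, the event $z_j>N$
has mass at most $81B\sigma^4/N^4$ in $W_b$. Choose first $\kappa_0$ and then
$N$ such that
\[
k^2\Bigl(\frac{16B_1}{\kappa_0^2}+\frac{81B\sigma^4}{N^4}\Bigr)
\le\frac{\eps^2}{(t_0+k\sqrt{B_1})^2}.
\]
Both can be taken polynomial in $2k\beta/\eps$, and we set
$D=\max\{8r,m3^{N+1}\}$. The Cauchy--Schwarz inequality and \eqref{eq:fourth}
now yield
\[
\int\phi\log(q^*/q)\dd P\le-\log(1-\eps)+\eps\le3\eps .
\]
On the remaining mass we use $q\ge\eps q_2$, Theorem~\ref{th:mix}(i) and
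\eqref{eq:FL}:
\[
\int(1-\phi)\log(q^*/q)\dd P\le2\delta\bigl(\omega/2+\log(1/\eps)\bigr)\le\eps .
\]
Adding the two bounds completes the proof.
\end{proof}

The proof of Theorem~\ref{th:main} uses the following consequence of
\cite[Theorem 8.14]{ab}. Suppose that membership in a family of sets with $W$
real parameters can be decided by $t$ arithmetic operations, exponentials and
comparisons. Then the Vapnik--Chervonenkis dimension of the family is polynomial
in $W$ and $t$.

\begin{proof}[Proof of Theorem \ref{th:main}]
We treat both parts together, taking $\eps=1/4$ in part (ii). Let $\Omega$ be
the regret bound for empirical measures, which is $O(\eps)$ in part (i) and
$\omega/2$ in part (ii). Let $g_0$ be the Gaussian density with mean zero and
covariance $(R^2/\eps)I$, and put
\[
L_0=\log(1/\eps)+\tfrac d2\log(2\pi R^2/\eps).
\]

All possible outputs are bounded by $e^{L_1}$, for some
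$L_1\ge L_0$ with $L_1=O(L_0+\tau d+D\log2d)$. The last term is absent in part
(ii). For the Gaussian components this follows from the bound $2^{-\tau}I$ on
their covariances. For $\pi_bg_b$, expand each square in orthonormal Hermite
polynomials $h_l$ and use Cram\'er's inequality $|h_l(t)|\le1.09\,e^{t^2/4}$
\cite[22.14.17]{abst}. This gives $\pi_bg_b\le(d+1)^D\int\pi_bg_b\dd x$.

Let $\bar\ell_q$ be $-\log q$ truncated to $[-L_1,L_1]$. For every output $q$
and $q^\circ=(1-\eps)q+\eps g_0$,
\begin{equation}\label{eq:trunc}
\bar\ell_q\le-\log q,\qquad
-\log q^\circ(x)\le\min\{\bar\ell_q(x)+2\eps,\;L_0\}+\frac{\eps\|x\|^2}{2R^2}.
\end{equation}

Draw $J=\lceil5(L_0+2)/\eps\rceil$ independent samples of size $n$, and run the
algorithm on the empirical measure $P_n$ of each. Select the output $q$ with the
smallest $\int\bar\ell_q\dd P_n$ on its own sample, and return $q^\circ$. With
probability at least $0.99$, all empirical second moments are at most $100JR^2$.
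The internal failure probabilities are taken to add up to at most $0.01$.

Every output is a sum of exponentials of quadratic polynomials multiplied by
polynomials. The number of parameters does not depend on $n$, and is within the
bound claimed for the sample size. By the result quoted above, the sets
$\{q>t\}$ have a dimension $v$ that is polynomial in this number. Integrating
the Vapnik--Chervonenkis inequality over the levels of $\bar\ell_q$ shows that
$n=O(L_1^2(v+\log J)/\eps^2)$ suffices for
\begin{equation}\label{eq:vc}
\Bigl|\int\bar\ell_q\dd(P_n-P)\Bigr|\le\eps
\end{equation}
to hold for all possible outputs and all $J$ samples, with probability at least
$0.99$.

Fix $q^*\in\M(k,\beta)$ within $\eps$ of the infimum of $L_P$. If
$L_P(q^*)>L_0+1$, then $L_P(q^\circ)<L_P(q^*)$ by \eqref{eq:trunc}. Otherwise,
note that $-\log q^*\ge0$. By Markov's inequality, each sample satisfies
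$L_{P_n}(q^*)\le L_P(q^*)+\eps$ with probability at least $\eps/(L_0+2)$. With
probability at least $0.99$ some sample does. Its output has
$\int\bar\ell_q\dd P_n\le L_P(q^*)+\eps+\Omega$, and hence so does the selected
output on its own sample. Now \eqref{eq:trunc} and \eqref{eq:vc} give
$L_P(q^\circ)\le L_P(q^*)+\Omega+5\eps$. In part (i) it remains to divide $\eps$
by an absolute constant. In part (ii), $q^\circ$ is a Gaussian mixture.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $q^*$ have $k$ components with covariance matrices at least $I$. On a
sample, let $u_j$ be the indicator of the set where the $j$th component density
is largest. Then $C(u_j)\preceq R^2I$. By Lemma~\ref{lem:fit} for the interval
$[1,\infty)$, refitting the components gives a list $\bth^*\in\Theta^k$, with
$\beta=R^2$, such that $F_{P_n}(\bth^*)\le2L_{P_n}(q^*)$. So
Theorem~\ref{th:mix}(i) bounds the empirical regret against $q^*$. Apart from
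this bound, the preceding proof used only that $-\log q^*\ge0$.
\end{proof}

\end{document}
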